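\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\def\ZZ{{\mathbb Z}}\def\QQ{{\mathbb Q}}\def\RR{{\mathbb R}}\def\CC{{\mathbb C}}\def\PP{{\mathbb P}}
\def\A{{\mathcal A}}\def\B{{\mathcal B}}\def\C{{\mathcal C}}\def\D{{\mathcal D}}\def\E{{\mathcal E}}
\def\F{{\mathcal F}}\def\J{{\mathcal J}}\def\K{{\mathcal K}}\def\L{{\mathcal L}}\def\N{{\mathcal N}}
\def\O{{\mathcal O}}\def\P{{\mathcal P}}\def\S{{\mathcal S}}\def\T{{\mathcal T}}\def\V{{\mathcal V}}
\def\X{{\mathcal X}}\def\Y{{\mathcal Y}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\gldim}{gldim}\DeclareMathOperator{\Ku}{Ku}
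\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
\newcommand{\uSdim}{\overline{\rm Sdim}\,}\newcommand{\lSdim}{\underline{\rm Sdim}\,}
\newcommand{\RG}{{\rm R}\Gamma}

\begin{document}
\title{Indecomposable categories of global dimension less than two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We consider admissible subcategories of derived categories of smooth complex projective varieties which have a numerical stability condition of global dimension less than two. We prove that if such a category is semiorthogonally indecomposable, then it is the derived category of a point or of a curve, or it has numerical rank two and a Gepner type stability condition of dimension $5/3$. In the last case, if some object has a two-dimensional space of self-extensions, then either the category is the Kuznetsov component of a smooth cubic threefold, or the moduli space of that object has the invariants of a Schoen surface. Both possibilities occur among categories of rank two.
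\end{abstract}
\maketitle

\section{Introduction}
Once a notion of dimension is available, one wants to list the objects of small dimension. For a triangulated category $\T$ there are the upper and lower Serre dimensions of Elagin--Lunts (\cite{EL}), and the global dimension $\gldim\sigma$ of a stability condition, due to Ikeda--Qiu (\cite{IQ}). Kikuta--Ouchi--Takahashi proved that $\uSdim\T\le\gldim\sigma$, and that the connected smooth proper categories with $\gldim\sigma<1$ are those of Dynkin quivers (\cite{KOT}). They asked when $\uSdim\T=\inf_\sigma\gldim\sigma$, and proposed to continue the classification. Sung showed that a connected admissible subcategory of $\D^b(X)$ with no exceptional object and with $\gldim\sigma<6/5$ is the derived category of a curve (\cite{Sun}).

The natural range of the problem is $\gldim\sigma<2$, where semistable objects are unobstructed, as they are on a curve. This range contains categories which are far from hereditary, such as the Kuznetsov component $\Ku(Y)$ of a cubic threefold $Y$ (\cite{BMMS,PY,LLPZ}). We describe the building blocks in the whole range.

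\begin{thm*}[Theorem \ref{main}]
Let $\T\neq0$ be an admissible subcategory of the derived category of a smooth complex projective variety, with a numerical stability condition $\sigma$ such that $\gldim\sigma<2$. Then $\T$ has an admissible subcategory of one of the following kinds:
\begin{enumerate}
\item the derived category of a point;
\item the derived category of a smooth projective curve of positive genus;
\item a category of numerical rank two, with negative definite Euler form and with a stability condition of Gepner type with respect to $(\S,5/3)$.
\end{enumerate}
If $\gldim\sigma<5/3$, there is one of the first two kinds. If $\T$ is semiorthogonally indecomposable, then
\[
\lSdim\T=\uSdim\T=\inf_{\sigma'}\gldim\sigma'\in\{0,\,1,\,5/3\}.
\]
\end{thm*}

Nothing is assumed about the rank of $\T$, or about the action of the Serre functor $\S$ on $\sigma$. We call the categories of the third kind \emph{sporadic}. In a sporadic category every nonzero object has $\dim\Ext^1\ge2$. If this bound is attained, we can say much more.

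\begin{thm*}[Theorem \ref{second}]
Let $\T$ be a sporadic category with an object $L$ such that $\dim\Ext^1(L,L)=2$. Then $L$ is stable, its moduli space $F$ is a smooth projective surface, and one of the following holds:
\begin{enumerate}
\item $\T\simeq\Ku(Y)$ for a smooth cubic threefold $Y$, and $F$ is its surface of lines;
\item $K_F$ is ample, $K_F^2=16$, $c_2(F)=8$ and $q(F)=4$.
\end{enumerate}
Both cases occur.
\end{thm*}

The categorical Torelli theorem of \cite{BMMS} recovers $Y$ from a category known to be $\Ku(Y)$; here the cubic is produced from an abstract category. The invariants in the second case are those of Schoen's surfaces (\cite{Sch,CMR}). We leave two questions open. We do not prove that every sporadic category contains such an object $L$, and in the second case we construct one example rather than all of them.

Several ideas are borrowed. The embedding of a curve and the use of objects with minimal $\Ext^1$ are close to \cite{Sun} and \cite{PY}. The positivity of heights in Section 2 is a form of the positivity lemma of Bayer--Macr\`i (\cite{BM}). Reading off the invariants of a moduli surface from the universal $\Ext$-complex goes back to Mukai (\cite{Muk}), and recovering a cubic from a tangent bundle to Clemens--Griffiths (\cite{CG}).

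The paper is organized as follows. Section 2 fixes notation and treats families over curves. Section 3 reduces the first theorem to rank two, and Section 4 completes its proof. Section 5 proves the second theorem.

\section{Preliminaries}
\subsection{Notation}
Throughout, $\T$ is an admissible subcategory of $\D^b(X)$, where $X$ is smooth and projective over $\CC$. We put $\tau:=\S[-1]$ and $\ext^i:=\dim\Ext^i$. Stability conditions $\sigma=(Z,\P)$ have the support property with respect to the numerical Grothendieck group $\N(\T)$. Recall that
\[
\gldim\sigma=\sup\{\phi(B)-\phi(A)\mid A,B\text{ semistable},\ \Hom(A,B)\ne0\},
\]
and that $\sigma$ is of \emph{Gepner type} with respect to $(\S,c)$ if $Z\circ\S=e^{i\pi c}Z$ and $\S\P(\phi)=\P(\phi+c)$. We write $m(E)$ for the mass, and $E^{\ge b}\to E\to E^{<b}$ for the Harder--Narasimhan truncation at $b$. Dual statements are obtained by passing to $\T^{\rm op}$, which is again admissible in $\D^b(X)$.

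\subsection{Global dimension less than two}
From now on $\gldim\sigma<2$. This condition is open, and invariant under $\widetilde{\rm GL}{}^+_2(\RR)$. In Sections 2 and 3 we therefore assume that $Z$ takes values in $\QQ+i\QQ$. The masses of objects then form a closed discrete set. We call $b\in\RR$ a \emph{rational phase} if $e^{i\pi b}$ is proportional to an element of $\QQ+i\QQ$. For such $b$ the heart $\P((b-1,b])$ is noetherian (\cite[Proposition 5.0.1]{AP}), and dually $\P([b,b+1))$ is artinian.

Fix $0<w<1/4$ with $\gldim\sigma<2-w$. If the phases of $A$ and $B$ all lie in an interval of length $w$, then $\Ext^i(A,B)=0$ for $i\neq0,1$. If moreover $\phi^-(A)>\phi^+(B)$, then
\begin{equation}\label{sign}
\chi(A,B)\le0,\quad\text{with equality if and only if }\RHom(A,B)=0.
\end{equation}

\begin{lem}\label{mass}
Let $A\to E\to B$ be a nonsplit triangle, with $A,B$ semistable and $0<\phi(B)-\phi(A)<1$. The Harder--Narasimhan polygon of $E$ lies in the triangle with vertices $0,Z(B),Z(E)$ and avoids $Z(B)$. In particular $m(E)<m(A)+m(B)$.
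\end{lem}
\begin{proof}
The phases of $E$ lie in $[\phi(A),\phi(B)]$, which gives the inclusion. If $Z(B)$ is a vertex, the top factor of $E$ embeds into $B$ in $\P(\phi(B))$ and has the same central charge. This splits the triangle.
\end{proof}

\subsection{Families over curves}
A \emph{family} over $B$ is a perfect complex on $X\times B$ whose fibres lie in $\T$. Applied to families, $\RHom$ denotes the resulting complex on the base.

\begin{lem}[{\cite[Proposition 3.3.2, Theorem 4.1.1]{AP}}]\label{AP}
In a family over a smooth connected curve, the semistable locus is open. A family of semistable objects extends to such a family over the smooth completion.
\end{lem}
\begin{proof}
We recall the argument, since \cite{AP} treats $\T=\D^b(X)$. Let $\phi$ be the phase of a semistable fibre. The noetherian heart $\P((\phi-1,\phi])$ induces a bounded t-structure on families, which is local on the base and has noetherian heart (\cite[Section 2]{AP}, and \cite[Section 5]{BL+} for admissible subcategories). If the fibre of $\E$ at $t$ is in the heart, a local parameter acts surjectively, hence bijectively, on $H^i(\E)$ for $i\ne0$. So these objects vanish near $t$. Now extend $\E$ arbitrarily, and divide $H^0(\E)$ by its maximal torsion subobject. The fibres of the quotient lie in $\P((\phi-1,\phi])$ and have phase $\phi$, so they are semistable.
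\end{proof}

Let $\E$ be a family of semistable objects of phase $\phi$ over a smooth connected projective curve $B$. Fix $t\in B$, and put $E:=\E_t$ and $Q_n:=\RG(B,\E(-nt))[1]$ for $n\in\ZZ$. There are triangles
\begin{equation}\label{Q}
E\longrightarrow Q_{n+1}\longrightarrow Q_n .
\end{equation}

\begin{lem}\label{family}
\begin{enumerate}
\item For every $\epsilon>0$, we have $Q_n\in\P([\phi,\phi+\epsilon))$ for $n\gg0$.
\item If $\Hom(E,\E_s)=0$ for general $s$, the first map in \eqref{Q} is nonzero for all $n$.
\item Every stable $E$ with $\Ext^1(E,E)\neq0$ is the fibre $\E_t$ of a family as in (2).
\end{enumerate}
\end{lem}
\begin{proof}
(1) For $W\in\P(<\phi)$ the complex $\RHom(\E,W)$ lies in positive degrees. By duality, $\Hom(Q_n,W)=H^0(B,\RHom(\E,W)\otimes\omega_B(nt))=0$. For $W\in\P(>\phi)$ the complex $\RHom(W,\E)$ has Tor-amplitude in positive degrees, so its first cohomology sheaf $\V$ is locally free and $\Hom(W,Q_n)=H^0(B,\V(-nt))$. This vanishes for $n\gg0$, and for all $n$ if $W\in\P(>\phi+1)$. Thus $Q_n\in\P([\phi,\phi+1])$.

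Take a rational phase $b\in(\phi,\phi+1)$. By \eqref{Q}, the objects $Q_n^{\ge b}$ form a descending chain in $\P([b,b+1))$. Its limit $W$ embeds into every $Q_n^{\ge b}$, so $W=0$.

(2) The complex $\RHom(E,\E)$ is a sheaf placed in degree one. Hence $\Hom(E,Q_n[-1])=0$.

(3) Since $\Ext^{<0}(E,E)=\Ext^2(E,E)=0$, the stack of complexes is algebraic and smooth at $E$ (\cite{Lie}). Choose a family over a curve with nonzero Kodaira--Spencer class at $E$, and apply Lemma \ref{AP}. The identity of $E$ does not extend to first order to a map $E\to\E_s$, so $\Hom(E,\E_s)$ vanishes generically.
\end{proof}

For any family over $B$, put $\deg\E:=[\RG(B,\E)]-\chi(\O_B)[E]\in\N(\T)$. This is additive in triangles, and $\deg(\E\otimes\ell)=\deg\E+(\deg\ell)[E]$ for a line bundle $\ell$. The \emph{height} of a semistable family is
\[
h(\E):=-\im\frac{Z(\deg\E)}{Z(E)}=\im\frac{Z(Q_n)}{Z(E)} .
\]
By Lemma \ref{family}(1), $h(\E)\ge0$.

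\section{Reduction to rank two}
In this section we assume that $\T\neq0$ has no exceptional object. Then $\chi(A,B)\le0$ for all stable objects $A,B$ of the same phase.

\subsection{Case of an isotropic object}
\begin{prop}[{cf.\ \cite{Sun}}]\label{curve}
If $\chi(E,E)=0$ for some stable $E$, there is a fully faithful functor $\D^b(B)\to\T$, where $B$ is a smooth projective curve of positive genus.
\end{prop}
\begin{proof}
Choose such an $E$ of minimal mass. The stable factors of a semistable object of class $[E]$ are isotropic, so every such object is stable. The algebraic space of simple complexes is smooth of dimension one at these objects. By Lemma \ref{AP} and Tsen's theorem, some open affine curve in it carries a universal family of stable objects of class $[E]$. This family extends over the completion $B$. The classifying map of $B$ is birational onto its image, hence injective by Zariski's main theorem. So for $s\ne t$ we have $\Hom(\E_s,\E_t)=0=\chi(\E_s,\E_t)$, that is, $\RHom(\E_s,\E_t)=0$. The Bondal--Orlov criterion (\cite{BO}) gives full faithfulness. Finally $B\neq\PP^1$, as there is no exceptional object.
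\end{proof}

For the rest of this section we assume that $\chi(E,E)<0$ for every stable $E$.

\subsection{Faces}
\begin{defn}
A nonzero thick subcategory $\C\subset\T$ is \emph{closed} if
\begin{enumerate}
\item it contains the stable factors of its objects;
\item it contains $\RG(B,\E\otimes\ell)$ for every line bundle $\ell$ and every semistable family $\E$ over a smooth connected projective curve $B$ which has one fibre in $\C$.
\end{enumerate}
Let $\C$ be closed, let $U=(u_0,u_1)$ have length at most $w$, and let $\B\subset\P([u_1-w,u_0])$ and $\B'\subset\P([u_1,u_0+w])$ be sets of objects. They define a \emph{face} of $\C$ over $U$:
\[
\F:=\{A\in\C\cap\P(U)\mid\RHom(A,\B)=0=\RHom(\B',A)\}.
\]
\end{defn}

The category $\T$ itself is closed. By \eqref{sign}, in a triangle $A_1\to A\to A_2$ of objects of $\C\cap\P(U)$, we have $A\in\F$ if and only if $A_1,A_2\in\F$. Moreover, if $E\in\F$ in \eqref{Q}, then all fibres of $\E$ satisfy the vanishing conditions, and so $Q_n\in\F$ for $n\gg0$.

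The following is the key lemma.

\begin{lem}\label{dense}
If $\F\ne0$, the phases of its stable objects are dense in $U$.
\end{lem}
\begin{proof}
Suppose not. Up to duality, there is an interval $(b-\epsilon,b+\epsilon)\subset U$ such that $\F_0:=\F\cap\P(\le b)$ is nonzero and $\F\cap\P((b,b+\epsilon))=0$. The function $\lambda:=-\im(e^{-i\pi b}Z)$ is nonnegative on the heart $\A:=\P((b-1,b])$. Let $\lambda_0$ be its infimum on nonzero objects of $\F_0$, and let $m_0$ be the least mass of a nonzero object of $\T$. Among the nonzero $E\in\F_0$ with $\lambda(E)<\lambda_0+m_0\sin\pi\epsilon$, choose one with $|Z(E)|$ minimal. It is stable.

We claim that every nonzero map $E\to A$ with $A\in\F_0$ is injective in $\A$, with cokernel in $\F_0$. Its image $I$ and its cokernel are quotients of objects of $\P(U)$. So they lie in $\P(U)$, and hence in $\F_0$. The kernel $K$ has $\lambda(K)=\lambda(E)-\lambda(I)<m_0\sin\pi\epsilon$. Therefore there is an exact sequence $0\to K_1\to K\to K_2\to0$ with
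\[
K_1\in\P((b-\epsilon,b]),\qquad K_2\in\P((b-1,b-1+\epsilon)).
\]
The triangle $E/K_1\to I\to K_2[1]$ lies in $\C\cap\P(U)$. Thus $K_2[1]\in\F\cap\P((b,b+\epsilon))=0$, and $K\in\P(U)$. If $K\ne0$, then $|Z(I)|<|Z(E)|$, contrary to the choice of $E$. This proves the claim.

Apply Lemma \ref{family} to $E$. We have $Q_n\in\F_0$ for $n\gg0$, and hence for all $n$, by the claim and \eqref{Q}. This is impossible for $n\ll0$, because $Z(Q_n)=Z(Q_0)+nZ(E)$.
\end{proof}

\begin{lem}\label{generate}
For every nonempty open $V\subset U$, the face $\F$ is contained in the thick subcategory generated by $\F\cap\P(V)$.
\end{lem}
\begin{proof}
Shrink $V$ so that $V=(a,b)$ with rational phases $a,b$, and so that the span of $\F\cap\P(V')$ in $\N(\T)_\QQ$ is the same for all nonempty open intervals $V'\subset V$. By duality it suffices to treat a semistable $E_0\in\F$ of phase $\ge b$. Fix $c\in V$ and put $\B_0:=\F\cap\P((a,c))$.

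Suppose that $E_j\in\F$ is defined and that $\Ext^1(E_j^{\ge b},G)\neq0$ for some $G\in\B_0$. Since $\Ext^2(E_j^{<b},G)=0$, a nonzero class lifts to an extension $G\to E_{j+1}\to E_j$. Then $E_{j+1}^{\ge b}$ is a proper subobject of $E_j^{\ge b}$ in $\P([b,b+1))$. So the process stops at some $j$, with $\RHom(E_j^{\ge b},\B_0)=0$.

Now $E_j^{\ge b}$ lies in the face over $(c,u_1)$ defined by $\B\cup\B_0$ and $\B'$. If it is nonzero, Lemma \ref{dense} gives a stable object $W$ of this face with phase in $(c,b)$. The class of $W$ is in the span of $\B_0$, so $\chi(W,W)=0$, a contradiction. Hence $E_j\in\F\cap\P(V)$.
\end{proof}

Say that a thick subcategory is \emph{spread} over an open interval $J$ if, for every nonempty open $V\subset J$, it is generated by its semistable objects with phases in $V$. Taking $\B=\B'=\emptyset$, we see that every closed subcategory is spread over $\RR$.

\subsection{Minimal closed subcategories}
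Let $\C$ be a closed subcategory whose image $\Lambda\subset\N(\T)$ has minimal rank.

\begin{lem}\label{negative}
If $A,B\in\C$ are nonzero and semistable with $0<\phi(A)-\phi(B)<w$, then $\chi(A,B)<0$.
\end{lem}
\begin{proof}
Suppose that $\RHom(A,B)=0$. The face over $J_1:=(\phi(B),\phi(B)+w)$ defined by $\B=\{B\}$ generates a thick subcategory $\X_1\ni A$, which is spread over $J_1$.

Given $\X_j$ spread over $J_j$, let $\Y_j$ be generated by the semistable objects of $\C\cap\X_j^\perp$ with phases in $J_j':=J_j-(0,w)$. For every sufficiently small neighbourhood $U$ of a point of $J_j'$, the category $\C\cap\X_j^\perp\cap\P(U)$ is a face. So $\Y_j$ is spread over $J'_j$ by Lemma \ref{generate}. Likewise, the semistable objects of $\C\cap{}^\perp\Y_j$ with phases in $J_{j+1}:=J_j'+(0,w)$ generate a subcategory $\X_{j+1}$ spread over $J_{j+1}$. Both sequences increase, and $B\in\Y_1$. Once $J'_j$ is longer than one, $\Y:=\Y_j$ is spread over $\RR$.

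We show that $\C':=\C\cap{}^\perp\Y$, which contains $A$, is closed. Let $E\in\C'$ have top factor $E^+$ of phase $\phi$, and let $G\in\Y\cap\P((\phi-w,\phi))$. From $\Ext^2(E^{<\phi},G)=0$ we get $\Ext^1(E^+,G)=0$. By \eqref{sign}, all stable factors of $E^+$ lie in ${}^\perp G$. Such objects $G$ generate $\Y$, so the first condition follows by induction. The second follows from \eqref{sign} in the same way, since $\chi(\E_s,G)$ is independent of $s$.

The functional $\chi(-,B)$ vanishes on $\C'$ but not on $B$. This contradicts the minimality of $\C$.
\end{proof}

\begin{prop}\label{admissible}
The subcategory $\C$ is admissible.
\end{prop}
\begin{proof}
Let $b'<b$ be rational phases with $b-b'<w/2$, and let $A\in\T$ satisfy
\begin{equation}\label{orth}
\Hom(\C\cap\P(>b),A)=0 .
\end{equation}
Suppose that there is a nonzero map $f:N\to A$ with $N\in\C\cap\P((b',b])$. The category $\A:=\C\cap\P((b-1,b])$ is noetherian, so we may assume that $f$ factors through no proper quotient of $N$. If $g:K\to N$ is a map in $\A$ with $fg=0$, then $f$ vanishes on the image of $g$, because $\Hom((\ker g)[1],A)=0$. Hence $g=0$. It follows that $A':={\rm Cone}(f)$ also satisfies \eqref{orth}.

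Fix a stable $G\in\C$ with phase in $(b,b+w/2)$. The sequence
\[
0\to\Ext^1(G,N)\to\Ext^1(G,A)\to\Ext^1(G,A')\to0
\]
is exact, and its first term is nonzero by Lemma \ref{negative}. So after finitely many such steps, \eqref{orth} holds with $b'$ in place of $b$.

Start with any $A\in\T$ and $b\gg0$, and repeat. For a rational phase $b\ll0$ we obtain a triangle $N\to A\to A'$ in which $N\in\C\cap\P(>b)$ and $A'$ satisfies \eqref{orth}. Let $G\in\C\cap\P((b,b+w))$. Then $\Ext^i(G,A')=0$ for $i\le0$ by \eqref{orth}. The same holds for $i\ge1$, because $\Ext^i(G,A)=\Ext^{i+1}(G,N)=0$. These objects $G$ generate $\C$, so $A'\in\C^\perp$. Thus $\C$ is right admissible in $\D^b(X)$, and hence admissible.
\end{proof}

\begin{prop}\label{ranktwo}
The map $Z:\Lambda_\RR\to\CC$ is an isomorphism, and $\chi(v,v)<0$ for all $0\ne v\in\Lambda_\RR$.
\end{prop}
\begin{proof}
Let $U$ be an open interval of length $w$. An object of $\C\cap\P(U)$ which has minimal mass among those of its class is semistable. Otherwise we could replace two of its Harder--Narasimhan factors by a nonsplit extension, and lower the mass (Lemmas \ref{negative} and \ref{mass}).

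Let $\K\subset\Lambda_\RR$ be the closure of the union of the rays through classes of semistable objects of $\C$. By the support property and Lemma \ref{dense}, $Z:\K\to\CC$ is proper and surjective. By the previous paragraph, $v+v'\in\K$ whenever $v,v'\in\K$ and the angle between $Z(v)$ and $Z(v')$ is less than $\pi w$. For a linear form $f$ on $\Lambda_\RR$, put
\[
\Phi(z):=\max\{f(v)\mid v\in\K,\ Z(v)=z\}.
\]
This function is positively homogeneous, and locally concave on $\CC\setminus\{0\}$. It is therefore concave on every line missing $0$, and by continuity on all of $\CC$. In particular $\Phi(z)+\Phi(-z)\le0$. Since $\K=-\K$, this says that $f$ is constant on each fibre of $\K\to\CC$. Then $\Phi$ is odd and concave, hence linear.

So $\K$ is a plane, and it spans $\Lambda_\RR$. By the first paragraph, each rational ray contains a semistable class $v$, and $\chi(v,v)<0$. A rational quadratic form with this property is negative definite.
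\end{proof}

\section{Serre dimension of sporadic categories}
\begin{defn}
We call $\T$ \emph{sporadic} if $\chi(v,v)$ is negative definite on $\N(\T)$ and there is a stability condition with $\gldim\sigma<2$ for which $Z:\N(\T)_\RR\to\CC$ is an isomorphism.
\end{defn}

Propositions \ref{gepner} and \ref{fivethirds} show that this agrees with the usage in the introduction. Let $\T$ be sporadic. Up to $\widetilde{\rm GL}{}^+_2(\RR)$ the central charge is rational, so Section 3 applies and $\T$ is spread over $\RR$.

Let $G\in\T$, and cover $[0,1]$ by finitely many short intervals $U$. For each $U$, the object $G$ is generated by finitely many semistable objects with phases slightly above $U$. By \eqref{sign}, their $\Ext$-groups to an object $E\in\P(U)$ have dimension linear in $[E]$. Hence $\dim\Hom(G,E)\le c_G\,m(E)$ for all $E$. By \cite[Theorem 2.35]{HR}, this mass--Hom bound implies that the semistable objects of a given class and phase have a proper good moduli space.

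\subsection{Gepner type}
Let $k\ge1$ be the minimum of $-\chi(E,E)$ over nonzero semistable objects, attained at $L$. We normalize $\sigma$ so that $L$ has phase $0$, $Z(L)=1$ and $\chi(v,v)=-k|Z(v)|^2$, and we identify classes with their central charges. Every nonzero object has mass at least $1$, so an object of mass less than $2$ is stable. The moduli space $F$ of $L$ is therefore a smooth proper algebraic space of dimension $k+1$.

If $E$ has Harder--Narasimhan factors $A_i$, the weak Mukai lemma (\cite[Lemma 2.4]{Sun}) gives $\ext^1(E,E)\ge\sum\ext^1(A_i,A_i)$. Each term is at least $1+k|Z(A_i)|^2$. So the least value of $\ext^1(E,E)$ is $k+1$, and it is attained exactly by the stable objects of mass $1$.

\begin{prop}\label{gepner}
There is $\delta\in\{1/3,1/2,2/3\}$ such that $\sigma$ is of Gepner type with respect to $(\S,1+\delta)$, and
\begin{equation}\label{euler}
\chi(x,y)=-k\re(\bar xy)+k\cot(\pi\delta/2)\im(\bar xy).
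\end{equation}
\end{prop}
\begin{proof}
The Serre functor acts on $\N(\T)$ as an isometry of determinant one, so $\tau$ acts as a rotation. All $\tau^jL$ are stable. Since $\Hom(\tau^jL,\tau^{j+1}L)$ and $\Ext^1(\tau^jL,\tau^{j+1}L)$ are nonzero, their phases increase in steps of some $\delta\in[0,1)$. The identity $\chi(x,x)=-\chi(x,\tau x)$ gives $\delta\ne0$ and \eqref{euler}. As the rotation preserves a lattice, $\delta\in\{1/3,1/2,2/3\}$.

The objects $G=\tau^jL[i]$ have all phases in $\frac13\ZZ$, or in $\frac12\ZZ$ if $\delta=1/2$. Given $A\ne0$ with top factor $A^+$, we can therefore choose $G$ with $\delta/2<\phi^+(A)-\phi(G)\le3/4$. Then $\chi(G,A^+)>0$. So $\Hom(G,A^+)\neq0$, and this group injects into $\Hom(G,A)$.

Let $\sigma'$ be the stability condition with central charge $Z$ and slicing $\P'(\phi)=\tau\P(\phi-\delta)$. The objects $G$ are stable for $\sigma$ and $\sigma'$, with the same phases. Applying the previous paragraph to both gives $|\phi^+_\sigma(A)-\phi^+_{\sigma'}(A)|\le3/4$, and dually for $\phi^-$. Hence $\sigma=\sigma'$ by \cite[Lemma 6.4]{Bri}.
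\end{proof}

\begin{lem}\label{height}
A nonconstant family of objects of $F$ over a smooth projective curve has height $h\ge\sqrt3/2$. The space $F$ is projective.
\end{lem}
\begin{proof}
Take the largest $n$ with $Q_n\notin\P([0,1/2])$. In the heart $\P((-1/2,1/2])$, the map $E\to Q_{n+1}$ has a nonzero kernel $K\in\P((-1/2,0])$ and a nonzero image $I\in\P([0,1/2])$. The cokernel lies in $\P([0,1/2])$, so $0\le\im Z(I)=-\im Z(K)\le h$. The real parts of $Z(I)$ and $Z(K)$ are nonnegative with sum $1$, and $|Z(I)|,|Z(K)|\ge1$. Hence $1\le h^2+1/4$.

The height is proportional to the degree of a determinant line bundle on $F$, which is thus strictly nef. A smooth proper algebraic space which is not projective contains a curve $B$ with $-[B]\in\overline{\rm NE}$ (\cite{Vil}). So $F$ is projective.
\end{proof}

\subsection{Case of $k=1$}
Suppose that $k=1$. Then $F$ is a surface, and it carries a universal family $\L$ because $\chi(L,L)=-1$. It is connected: on a component $F'$, the number $c_2(\RHom(L,\L)[1])$ depends only on the class of $L$, and it is $1$ if $L\in F'$ and $0$ otherwise.

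Let $\L_1,\L_2$ be the pullbacks of $\L$ to $F\times F$. Near the diagonal $\Delta$, the complex $\RHom(\L_1,\L_2)$ is $\O\to\O^2$, given by equations of $\Delta$. Hence
\begin{equation}\label{ext}
\RHom(\L_1,\L_2)\simeq I_\Delta\otimes D[-1]
\end{equation}
for a line bundle $D$. Restricting determinants gives $D|_\Delta\simeq\omega_F^{-1}$. Let $P$ be the $H^1\otimes H^1$-component of $c_1(D)$. Let $C\in{\rm NS}(F)$ be the sum of its other two components, and put $n:=C^2$.

\begin{prop}\label{surface}
If $k=1$, then $\delta=2/3$, the class $C$ is ample, $K_F\equiv(n-2)C$ and $P|_\Delta\equiv(1-n)C$. The map $\Lambda^2H^1(F,\QQ)\to H^2(F,\QQ)$ is surjective, and
\[
(n,K_F^2,c_2,q,b_2)=(5,45,27,5,45)\quad\text{or}\quad(4,16,8,4,22).
\]
\end{prop}
\begin{proof}
The component of ${\rm ch}(\L)$ in $H^0(\Omega_F^2)\otimes H^*(X)$ vanishes. Indeed, at each point it is a trace containing the square of the Kodaira--Spencer class (cf.\ \cite{KM}), and $\Ext^2(L,L)=0$. So the even K\"unneth components of ${\rm ch}(\L)$ on $F$ are algebraic. The even-even part of the Chern character of \eqref{ext} can therefore be computed in $\N(\T)$.

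Put $r:=4\cos^2(\pi\delta/2)\in\{1,2,3\}$, $v:=[L]$ and $u:=(1+i\tan(\pi\delta/2))/2$. Then $\chi(v,u)=0$, $\chi(u,v)=-1$ and $\chi(u,u)=-1/r$. After a formal twist by a $\QQ$-divisor, the numerical Chern character of $\L$ is $\alpha v+\beta u$, where $\alpha=1+a\cdot{\rm pt}$ and $\beta=-C+b\cdot{\rm pt}$ for some $a,b\in\QQ$. By Lemma \ref{height}, $C$ is strictly nef.

Write $K=K_F$, and let $\vee$ change the sign on $H^2$. By \eqref{ext} and Riemann--Roch,
\[
\alpha^\vee\boxtimes\alpha+\beta^\vee\boxtimes\alpha+\tfrac1r\beta^\vee\boxtimes\beta
\]
is the even-even part of
\[
e^{C\boxtimes1+P}-\Delta_*\Bigl(1-\frac K2+\frac{K^2}6-\frac{c_2}{12}\Bigr).
\]
Bidegrees $(0,4)$ and $(4,0)$ give $a=-1$ and $b=n/2$. Put $\mu:=n/r$. Bidegrees $(2,4)$, $(2,2)$ and $(4,4)$ give
\begin{gather}
K\equiv(\mu-2)C,\qquad [\Delta]^{2,2}=\tfrac12P^2+\tfrac1rC\boxtimes C,\label{diag}\\
1-\frac n2+\frac{n\mu}4=\frac{P^4}{24}-\frac{K^2}6+\frac{c_2}{12}.\notag
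\end{gather}
From $D|_\Delta\simeq\omega_F^{-1}$ we get $P|_\Delta\equiv(1-\mu)C$. Restricting the formula for $[\Delta]^{2,2}$ to $\Delta$, and squaring it, gives
\[
b_2=\tfrac12n(\mu-1)^2+\mu,\qquad \tfrac14P^4=b_2-2\mu+\mu^2 .
\]
In particular $n>0$, so $C$ is ample. Substituting into $4q=2+b_2-c_2$, we find
\[
4q=2\mu^2-\mu-10-\tfrac12n(\mu^2-4\mu+1).
\]
The solutions in integers $n>0$, $q\ge0$ are the following.
\[
\begin{array}{c|ccccc}
(r,n)&(1,3)&(1,4)&(1,5)&(1,7)&(3,12)\\ \hline
q&2&4&5&1&3\\
b_2&9&22&45&133&58
\end{array}
\]
In each case $\mu\ne1$, so $C$ lies in the image of $\Lambda^2H^1$. By \eqref{diag}, so does all of $H^2$. The resulting inequality $b_2\le q(2q-1)$ leaves only $(1,4)$ and $(1,5)$.
\end{proof}

\subsection{Case of arbitrary $k$}
\begin{prop}\label{fivethirds}
Every sporadic category has $\delta=2/3$.
\end{prop}
\begin{proof}
Suppose that $\delta\le1/2$. Then $k\ge2$ by Proposition \ref{surface}. We first find a rational curve in $F$. Up to $\tau$ and shifts, it suffices to find a family over $\PP^1$ of stable objects of class $\pm\tau^j[L]$ with nonzero height.

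If $\delta=1/3$, take the cones of a pencil of maps $L\to\tau L$. They are stable by Lemma \ref{mass}, and the height is $\sqrt3/2$.

If $\delta=1/2$, take a general $N\in F$. The spaces $\Hom(L,\tau L)$, $\Hom(\tau L,\tau^2N)$ and $\Hom(L,\tau^2N)$ have dimensions $k+1$, $k$ and $k$. A pencil in the second space therefore extends to a complex on $\PP^1$,
\[
L\boxtimes\O(-d)\xrightarrow{\ \theta\ }\tau L\boxtimes\O\longrightarrow\tau^2N\boxtimes\O(1),\qquad d\ge0,
\]
whose maps vanish nowhere. The cone $A$ of $\theta_t$ is stable of class $i-1$. The cone of the induced map $A\to\tau^2N$ has class $-i$. By Lemma \ref{mass}, its polygon lies in the triangle with vertices $0,1-i,-i$ and avoids $1-i$. The last edge has length at least $1$, so it starts at $0$. This gives a stable family of height $d+1$.

For a family $\E$ over $\PP^1$ of objects of $F$, formula \eqref{euler} gives
\[
-K_F\cdot\PP^1=\chi(\deg\E,L)-\chi(L,\deg\E)=2k\cot(\pi\delta/2)\,h(\E).
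\]
So $K_F$ is not nef. By the cone theorem, some rational curve has anticanonical degree at most $k+2$. Lemma \ref{height} now gives $\sqrt3\,k\cot(\pi\delta/2)\le k+2$. Hence $\delta=1/2$ and $k=2$, and every rational curve has anticanonical degree at least $4$. An extremal ray of length $4$ on a smooth threefold contracts it to a point. So a component of $F$ is Fano, and it is $\PP^3$ by \cite{CMS}.

This component carries a universal family $\L$. On a line we have $\deg\L=x-i$ with $x\in\QQ$. The numbers $\chi(L,\deg\L)=-2x-2$ and $\chi(\deg\L,\deg\L)=-2x^2-2$ are integers, so $x\in\ZZ$. Thus the rank two reflexive sheaf $\RHom(L,\L)[1]$, for $L\in\PP^3$, has even $c_1$. Its only singularity is at $L$, where it is the cokernel of $\O\to\O^3$ given by local coordinates, so $c_3=1$. This contradicts $c_3\equiv c_1c_2\pmod2$ (\cite[Section 2]{Har}).
\end{proof}

\begin{thm}\label{main}
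Let $\T\ne0$ have a stability condition with $\gldim\sigma<2$. Then $\T$ has an admissible subcategory which is the derived category of a point, or of a curve of positive genus, or is sporadic. A sporadic category has a stability condition of Gepner type with respect to $(\S,5/3)$. If $\gldim\sigma<5/3$, the subcategory can be taken to be of the first two kinds. If $\T$ is semiorthogonally indecomposable, then
\[
\lSdim\T=\uSdim\T=\inf_{\sigma'}\gldim\sigma'\in\{0,1,5/3\}.
\]
\end{thm}
\begin{proof}
An exceptional object gives a subcategory of the first kind. If there is none, apply Propositions \ref{curve}, \ref{admissible} and \ref{ranktwo}; note that $\sigma$ restricts to the closed subcategory $\C$. Propositions \ref{gepner} and \ref{fivethirds} give the Gepner property. By \cite[Proposition 3.9, Corollary 4.4]{KOT}, the three invariants of a sporadic category equal $5/3$. In particular $\gldim\sigma\ge5/3$ if $\C$ occurs. For curves they equal $1$ by \cite[Theorem 5.16]{KOT}.
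\end{proof}

\section{Sporadic categories with a moduli surface}
In this section $\T$ is sporadic with $k=1$. We prove the following.

\begin{thm}\label{second}
Either $n=5$ and $\T\simeq\Ku(Y)$ for a smooth cubic threefold $Y$ whose surface of lines is $F$, or $n=4$ and $(K_F^2,c_2,q)=(16,8,4)$. Both cases occur.
\end{thm}

Put $\zeta:=e^{i\pi/3}$ and $R:=\S^{-1}[2]$. Then $R$ raises phases by $1/3$, we have $\tau=R^{-1}[1]$, and $\iota:=R^3[-1]$ induces an automorphism of $F$. With the twist used in Proposition \ref{surface}, $\deg\L|_B=-(C\cdot B)\zeta$ for a curve $B$. Since $C$ is proportional to $P|_\Delta$, the Albanese map $a$ of $F$ is finite. So $F$ contains no rational curve.

\subsection{Triangles and reconstruction}
Let $L,M\in F$, so that $\chi(L,RM)=0$. By Lemma \ref{mass}, a nonzero map $L\to RM$ extends to a triangle
\begin{equation}\label{tri}
L\longrightarrow RM\longrightarrow\tau L',\qquad L'\in F.
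\end{equation}
A pencil of such maps would give a rational curve, so $\dim\Hom(L,RM)\le1$. Rotating \eqref{tri} replaces $(L,M,L')$ by $(M,\iota^{-1}L',L)$. It follows that any two of $L,M,L'$ determine the third.

Let $I\subset F\times F$ be the zero scheme of the determinant of $\RHom(\L_1,R\L_2)$. By \eqref{euler}, this determinant is a section of a line bundle of class $C$ on each factor. Its derivative in the variable $L$ is the map $\Ext^1(L,L)\to\Ext^1(L,RM)$, whose cokernel is $\Ext^1(L,\tau L')=\Hom(L',L)^*$. So this derivative vanishes exactly when $L'=L$, which is a locus of dimension at most two. Hence $I$ is a reduced divisor.

Put $\Gamma_M:=\{L\mid(L,M)\in I\}$. By Serre duality, $\Hom(RM,\tau L')\ne0$ if and only if $L'\in\Gamma_M$. So $s:L\mapsto L'$ is a bijective endomorphism of $(\Gamma_M)_{\rm red}$.

\begin{lem}\label{conservative}
If $A\in{\rm Ind}\,\T$ satisfies $\RHom(\L,A)=0$, then $A=0$.
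\end{lem}
\begin{proof}
We first show that $L,RL,R^2L$ generate $\T$, for any $L\in F$. Their shifts give a stable object $G_j$ of each phase $j/3$. Let $E\in\P(<j/3+1/2)$ and $b:=j/3+1/6$. Then $\Ext^2(E^{<b},G_j)=0$, and $\chi(E^{\ge b},G_j)<0$ unless $E^{\ge b}=0$. As in Lemma \ref{generate}, finitely many extensions by $G_j$ bring $E$ into $\P(<b)$. Repeating this with decreasing $j$ gives a map $E'\to E$ with $\phi^+(E')\ll0$, whose cone is generated by the $G_j$. This map is zero, so $E$ is a summand of its cone.

Take $M$ general and $\Gamma:=(\Gamma_M)_{\rm red}$. The triangles \eqref{tri} form a triangle of families
\[
\L\otimes\ell\longrightarrow RM\boxtimes\O_\Gamma\longrightarrow\tau s^*\L\otimes\ell'
\]
for line bundles $\ell,\ell'$ on $\Gamma$. Additivity of $\deg$, summed over the components, gives $\deg\ell'-\deg\ell=C\cdot\Gamma>0$. Put $\V_j:=\RHom(R^j\L,A)|_\Gamma$. Apply $\RHom(R^j(-),A)$ to the triangle for $j=1,3,2$, and use $\RHom(\L,A)=\RHom(R^3\L,A)=0$. We obtain
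\[
\V_1\simeq W_1\otimes\ell,\qquad s^*\V_2\simeq W_2\otimes\ell',\qquad\V_2\otimes\ell^{-1}\simeq s^*\V_1\otimes\ell'^{-1},
\]
where $W_1,W_2$ are graded vector spaces. Pull the last isomorphism back by $s$. It identifies $W_2$ tensored with a line bundle of degree $C\cdot\Gamma$, and $W_1$ tensored with one of degree $-C\cdot\Gamma$. So $W_1=W_2=0$, and $A$ is right orthogonal to $L,RL,R^2L$ for $L\in\Gamma$.
\end{proof}

\begin{prop}\label{reconstruct}
The pair $(F,P)$ determines $\T$ up to equivalence.
\end{prop}
\begin{proof}
Since $D|_\Delta\simeq\omega_F^{-1}$, the class $P$ determines $D$ up to twisting $\L$ by a line bundle. Consider the functor $\D_{\rm qc}(F)\to{\rm Ind}\,\T$ with kernel $\L$. Its right adjoint is continuous, and conservative by Lemma \ref{conservative}. By the Barr--Beck theorem (\cite[Section 4.7]{Lur}), ${\rm Ind}\,\T$ is the category of modules over an algebra $\K$ for the convolution $*$ on $\D_{\rm qc}(F\times F)$.

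By \eqref{ext}, $\K=I_\Delta\otimes\J[1]$ with $\J:=D\otimes{\rm pr}_1^*\omega_F$. The unit spans $\Hom(\O_\Delta,\K)=\CC$, and its cone is $\J[1]$. So it suffices to show that any two algebra structures on $\K$ with this unit are equivalent. We extend the identity to a unital $A_\infty$-morphism by the usual induction. The obstruction to the $j$-th component, for $j\ge2$, lies in
\[
\Hom\bigl((\J[1])^{*j},\K[2-j]\bigr)=\Hom\bigl(\J^{*j},I_\Delta\otimes\J[3-2j]\bigr).
\]
The fibres of $\J*\J$ are the cohomology of line bundles of class $K_F+C$. By Kodaira vanishing, $\J*\J$ lies in degree $0$. Hence $\J^{*j}$ lies in degrees $\le2j-4$, and the group vanishes.
\end{proof}

\subsection{Case of $n=5$}
Here $\Lambda^2H^1(F,\QQ)\to H^2(F,\QQ)$ is an isomorphism, so $\Lambda^2V=H^0(\omega_F)$ for $V:=H^0(\Omega_F)$. Let $p$ and $p'$ be the $H^{1,0}\otimes H^{0,1}$-parts of $P$ and of its transpose. By \eqref{diag}, $\Lambda^2p=\Lambda^2p'$, and this tensor is nondegenerate. Thus $p'=\pm p$, and the sign is positive because $P|_\Delta\ne0$. So $P$ is symmetric and nondegenerate. It is then determined by $F$, through $P|_\Delta=-\frac43K_F$.

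For a smooth cubic threefold $Y$, the category $\Ku(Y)$ is sporadic, and its moduli surface is the surface of lines (\cite{BMMS,PY}). By Proposition \ref{reconstruct}, it remains to show that $F$ is the surface of lines of a smooth cubic.

\begin{lem}\label{abel}
On $I$ we have $da(L)+da(L')+da(\iota M)=0$. For general $L$, no triangle \eqref{tri} has $L'=L$. Each component of $I$ dominates $F$ through each of $L$, $M$ and $L'$.
\end{lem}
\begin{proof}
Apply $\det\RHom(\L,-)$ to \eqref{tri}. By Serre duality, $D|_{F\times L}\otimes D|_{L'\times F}$ depends only on $M$. Since $P$ is symmetric and nondegenerate, $da(L)+da(L')=\beta\,da(M)$ for some $\beta\in{\rm End}(V^*)$. Rotation gives $da(M)+da(L)=\beta\iota^{-1}da(L')$. Fix $M$. The tangent vectors of the ample curve $\Gamma_M$ span $V^*$, so the two relations give $\beta=-\iota$.

Suppose that $L'=L$ occurs for general $L$. Then $L\mapsto M$ is a dominant rational self-map of $F$ which acts on $V^*$ by $-2\iota^{-1}$. This is impossible, since on a surface of general type both this map and $\iota$ have finite order. In particular $\Gamma_M\ne F$ for all $M$. So every component of $I$ dominates the factor $M$, and by rotation also the other two.
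\end{proof}

For general $L$, let $\gamma(L)$ be the line $\PP(da(T_LF))$ in $\PP(V^*)=\PP^4$. Since $\Lambda^2V=H^0(\omega_F)$,
\begin{equation}\label{plucker}
\text{the Pl\"ucker coordinates of the lines $\gamma(L)$ satisfy no linear relation.}
\end{equation}
In particular $F$ has no pencil of genus at least two. So the surface $a(F)$ is not fibred in elliptic curves, and its Gauss map $\gamma$ is generically finite. The only surface containing a two-dimensional family of lines is the plane. Hence the lines $\gamma(L)$ sweep out a hypersurface $Y\subset\PP^4$, which is not a hyperplane by \eqref{plucker}. Let $e$ be the degree of the map $\PP(T_F)\dashrightarrow Y$.

\begin{lem}\label{degree}
We have $e\cdot\deg Y\le18$ and $e\ge5+\deg\gamma$.
\end{lem}
\begin{proof}
Let $\O(-\eta)\subset T_F$ and $\O(-\xi)\subset\Omega_F$ be the tautological subbundles on $\PP(T_F)=\PP(\Omega_F)$. Then $\eta=\xi+K_F\equiv\xi+3C$. Since $\Hom(L,\tau L)=T_L^*F$, there is a universal map $\L(-\xi)\to\tau\L$. Its cones are stable by Lemma \ref{mass}. On a curve $B$ they have height
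\[
\im\Bigl((C\cdot B)\zeta-\frac{\xi\cdot B}{\zeta^2-1}\Bigr)=\frac{\eta\cdot B}{2\sqrt3}.
\]
So $\eta$ is nef. The map to $Y$ is given by sections of $\eta$, and therefore $e\cdot\deg Y\le\eta^3=K_F^2-c_2=18$.

Let $L$ be general. On the reduced curve $\{M\mid(L,M)\in I\}$, the map $M\mapsto T_L\Gamma_M\in\PP(T_LF)$ is given by two sections of $\O(I)$. They have no common zero by Lemma \ref{abel}. So this map is finite of degree $C^2=5$, and a general $y\in T_LF$ is tangent to five curves $\Gamma_{M_i}$. The corresponding points $L_i'$ are distinct, and by Lemma \ref{abel} the vectors $ds(y)\in T_{L_i'}F$ all map to $-da(y)$. The pairs $(L,L'_i)$ vary in dimension three, so $\gamma(L_i')\neq\gamma(L)$. Adding the points $L''$ with $\gamma(L'')=\gamma(L)$, we find $5+\deg\gamma$ preimages of a general point of $Y$.
\end{proof}

\begin{prop}
The hypersurface $Y$ is a smooth cubic, and $F$ is its surface of lines.
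\end{prop}
\begin{proof}
By Lemma \ref{degree}, $\deg Y\le3$. Suppose that $Y$ is a cone. Then the lines $\gamma(L)$ pass through the vertex, or they project to a ruling of a surface of degree two or three. Such a ruling is a curve of degree at most three in the Pl\"ucker $\PP^5$. Both cases contradict \eqref{plucker}.

At a general point of the threefold $I$, Lemma \ref{abel} shows that $\gamma(L)$, $\gamma(L')$ and $\gamma(\iota M)$ are coplanar. They are distinct, since each pair varies in dimension three. A smooth quadric contains no such triple. Hence $Y$ is a cubic, $e=6$, and $\gamma$ is birational.

Suppose that $Y$ is singular. Write it as $x_0f_2+f_3=0$, with $f_2$ and $f_3$ coprime. The curve $\Sigma=\{f_2=f_3=0\}\subset\PP^3$ has $h^1(\O_\Sigma)=4$. On the projection of a general line $\gamma(L)$, the form $f_2$ is nonzero and divides $f_3$. Its zeros form a subscheme of length two of $\Sigma$, which determines $\gamma(L)$.

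If this subscheme is reduced, $F$ is birational to the symmetric square of a component of $\Sigma$, or to the product of two distinct components. Then $q\le4$, a contradiction. Otherwise the subscheme is a point $z\in\Sigma$ with a tangent direction. As $F$ is not ruled, either $z$ is constant, or it moves in a curve along which both $f_2$ and $f_3$ are singular. Such a curve is a line, by coprimality. In both cases all the projected lines meet a fixed line, contrary to \eqref{plucker}.

So $Y$ is smooth, and $F$ is birational to its surface of lines. Both surfaces have ample canonical class, so they are isomorphic.
\end{proof}

\subsection{Case of $n=4$}
It remains to construct an example. Let $Y$ be the Fermat cubic $W=x_1^3+\dots+x_5^3=0$. Let $G=\mu_3^2\rtimes\ZZ/2\subset{\rm GL}_2$ be the symmetry group of $x^3+y^3$. Put
\[
\tilde H:=G\times G\times\mu_3\subset{\rm GL}_5,\qquad H:=\tilde H/\mu_3\simeq G\times G,
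\]
where the quotient is by scalars. For $g=(g_1,g_2,g_3)\in\tilde H$, write $\det g_j=\zeta^{d_j}$ with $d_j\in\ZZ/6$. Then $(a_1,a_2):=(d_1+d_3,d_2+d_3)$ is a homomorphism $H\to(\ZZ/6)^2$. Pulling back the Heisenberg class gives a $2$-cocycle on $H$, with commutator
\[
\alpha(g,g')=\zeta^{a_1(g)a_2(g')-a_2(g)a_1(g')}.
\]
Let $\T_0$ be the category of $H$-equivariant objects of $\Ku(Y)$, twisted by this cocycle. It is a semiorthogonal component of the derived category of the quotient stack of $Y$ by a finite central extension of $H$. So it is admissible in some $\D^b(X)$ by \cite{BLS}.

\begin{lem}\label{HH}
The even and odd Hochschild homology of $\T_0$ have dimensions $2$ and $8$.
\end{lem}
\begin{proof}
For $g\in\tilde H$, let $\Omega_g$ be the Jacobian ring of $W|_{(\CC^5)^g}$ tensored with the volume form. We place it in the parity of $\dim(\CC^5)^g$. The orbifold decomposition (\cite{Bar}) gives
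\[
{\rm HH}_*(\T_0)=\bigoplus_{[g]\subset\tilde H}\bigl(\Omega_g\otimes\alpha(g,-)\bigr)^{Z(g)}.
\]
Indeed, for $h\in H$, the lifts $g$ with $(\CC^5)^g\ne0$ give the primitive cohomology of $Y^h$, by Griffiths residues. The remaining cohomology of $Y^h$ is a trivial representation. Its dimension is the number of the other lifts, plus two for $\O_Y$ and $\O_Y(1)$.

The formula factors over the three blocks. For each conjugacy class in $G$, we list the pairs $(d,c)$ such that $\det g=\zeta^d$ and $\det^c$ occurs in the $Z(g)$-module $\Omega_g$.
\[
\begin{array}{l|l|l}
g&(d,c)&\text{parity}\\ \hline
1&(0,1),\ (0,5)&\text{even}\\
{\rm diag}(\zeta^2,\zeta^4)&(0,0),\ (0,3)&\text{even}\\
{\rm diag}(1,\zeta^{\pm2})&\text{none}&\\
\text{the two nontrivial scalars}&(2,0),\ (4,0)&\text{even}\\
\text{the transposition}&(3,2),\ (3,4)&\text{odd}\\
\text{its two nontrivial scalar multiples}&(1,0),\ (5,0)&\text{even}
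\end{array}
\]
An invariant requires both $(d_1,-a_2)$ and $(d_2,a_1)$ to be in this list.

If $d_3=0$, the third block gives one odd class when $a_1\not\equiv a_2\pmod3$, and nothing otherwise. The solutions are $(d_1,d_2)=(\pm1,0)$ and $(0,\pm1)$, giving four odd classes.

If $d_3=2$, the third block gives one even class when $a_1\equiv a_2\pmod 3$, and nothing otherwise. The solutions are $(a_1,a_2)=(0,0)$, which is even, and $(2,5)$ and $(5,2)$, which are odd. The case $d_3=4$ is symmetric.
\end{proof}

\begin{prop}
The category $\T_0$ is sporadic, with $k=1$ and $n=4$.
\end{prop}
\begin{proof}
By Lemma \ref{HH}, $\N(\T_0)$ has rank at most two. The group $H$ acts trivially on $\N(\Ku(Y))$. By adjunction, objects induced from $\Ku(Y)$ satisfy
\[
\chi_{\T_0}(A,B)=\chi_{\Ku(Y)}(A,B)/|H|,
\]
where the equivariant structures are forgotten on the right. So induced objects span $\N(\T_0)_\QQ$, the formula holds for all objects, and the Euler form is negative definite.

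The stability condition on $\Ku(Y)$ is $H$-invariant, by the argument of Proposition \ref{gepner}. It induces a stability condition on $\T_0$, in which an object is semistable if its underlying object is (\cite{MMS}). Its global dimension is at most $5/3$, so $\T_0$ is sporadic.

The diagonal $G\subset H$ preserves the line $\{x_1+x_3=x_2+x_4=x_5=0\}\subset Y$. The cocycle is trivial on it, since its image in $(\ZZ/6)^2$ is cyclic. Induce the ideal sheaf of this line from $G$ to $H$. The result is a semistable $L\in\T_0$ whose underlying object is a sum of $18$ ideal sheaves of lines. So $\chi(L,L)=-18^2/324=-1$, and $k=1$.

The odd Hochschild homology of the Kuznetsov component of a cubic threefold has dimension $10$. By Lemma \ref{HH}, $\T_0$ is not such a component, and hence $n=4$.
\end{proof}

This proves Theorem \ref{second}. The classification of indecomposable categories with $\gldim\sigma<2$ is thereby reduced to deciding whether $k\ge2$ can occur, and to determining the pairs $(F,P)$ with $n=4$.

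\end{document}
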